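\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\tB}{\tilde{B}}
\newcommand{\td}{\tilde{d}}
\newcommand{\scal}{\operatorname{scal}}
\begin{document}
\title[Volume growth and ALE ends]{Volume growth and ALE ends without a non-collapsing assumption}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that a complete Riemannian manifold of dimension $n\ge3$ whose curvature tensor lies in $L^{n/2}$ has at most Euclidean volume growth. Its asymptotic volume ratio exists and equals $\sum 1/|\Gamma|$, summed over the ends asymptotic to flat cones $\mathbf{R}^n/\Gamma$. We assume no field equation, Sobolev inequality, lower volume bound or Betti number bound. The same conclusions hold if $|Rm|=o(r^{-2})$. For Bach-flat, scalar-flat metrics in dimension $4$ these ends are ALE of order $2$. This extends theorems of Tian and Viaclovsky.
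\end{abstract}
\maketitle

\section{Introduction}

A metric on a $4$-manifold is called Bach-flat when it is stationary for the $L^2$ norm of the Weyl tensor, that is, when
\begin{align*}
\nabla^k\nabla^lW_{ikjl}+\tfrac12R^{kl}W_{ikjl}=0 .
\end{align*}
Einstein, half conformally flat and scalar-flat K\"ahler metrics all have this property. If the scalar curvature is constant, the equation takes the form
\begin{align}\label{critical}
\Delta Ric=Rm*Ric,
\end{align}
see \cite[Section 2]{TV1}. A solution of such a system, in any dimension, is called a critical metric.

Let $(X^n,g)$ be complete and connected, with base point $p$. Put $r(x)=d(p,x)$, and let $\omega_n$ be the volume of the Euclidean unit ball. An end of $X$ is asymptotically locally Euclidean (ALE) of order $\tau>0$ if it has coordinates in $(\mathbf{R}^n\setminus\overline B)/\Gamma$ in which
\begin{align*}
\partial^k(g_{ij}-\delta_{ij})=O(r^{-\tau-k})\quad\text{for all }k\ge0 .
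\end{align*}
Here $B$ is a ball about the origin and $\Gamma\subset O(n)$ is a finite group acting freely on $S^{n-1}$. For order $0$ the bound is $o(r^{-k})$. We call $X$ ALE if finitely many such ends cover the complement of a compact set.

Ricci-flat manifolds with Euclidean volume growth and $Rm\in L^{n/2}$ are ALE, by Bando, Kasue and Nakajima \cite{BKN}. Tian and Viaclovsky \cite[Theorem 1.1]{TV1} proved that a complete Bach-flat, scalar-flat $4$-manifold with $Rm\in L^2$ is ALE of order $0$, provided that it satisfies the Euclidean Sobolev inequality and $b_1(X)<\infty$. The difficult step is an upper bound for the volume growth. In \cite{TV2} they showed that one may either drop the assumption on $b_1$, or weaken the Sobolev inequality to $Vol(B(x,s))\ge vs^4$ for all $x$ and $s$. Related results in higher dimensions are in \cite{CW}. The order of decay was improved by Streets \cite{Streets}, and the optimal order $2$ was obtained by Ache and Viaclovsky \cite{AV}. These volume estimates all assume non-collapsing at every point and every scale. Ours does not.

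\begin{theorem}\label{bach}
Let $(X,g)$ be a complete, noncompact, Bach-flat and scalar-flat $4$-manifold with $\int_X|Rm|^2dV_g<\infty$. Then, with an absolute constant $C$,
\begin{align*}
Vol(B(x,r))\le C\Big(1+\int_X|Rm|^2dV_g\Big)r^4\quad\text{for all }x\in X,\ r>0 .
\end{align*}
Moreover
\begin{align*}
\lim_{r\to\infty}\frac{Vol(B(p,r))}{\omega_4r^4}=\sum_E\frac1{|\Gamma_E|},
\end{align*}
where $E$ runs over the ALE ends of $X$, and each of these is ALE of order $2$. If in addition
\begin{align}\label{thick}
\liminf_{x\to\infty}\ r(x)^{-n}\,Vol\big(B(x,r(x)/2)\big)>0
\end{align}
(here $n=4$), then $X$ is ALE of order $2$.
\end{theorem}

\begin{remark}
Condition (\ref{thick}) is necessary for $X$ to be ALE, and it follows from the Sobolev inequality \cite[Lemma 6.1]{TV1}. If $X$ has one end, the theorem shows that $\limsup r^{-4}Vol(B(p,r))>0$ is already enough, exactly as in the Ricci-flat case.
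\end{remark}

The Bach equation is needed only for the pointwise decay. The volume estimate is a case of the following inequality, which holds for every complete metric.

\begin{theorem}\label{volume}
For $n\ge3$ and $\kappa>0$ there is a constant $C=C(n,\kappa)$ such that every ball in a complete $n$-manifold satisfies
\begin{align*}
\frac{Vol(B(p,r))}{r^n}\le\max\Big\{(1+\kappa)\omega_n,\ C\int_{B(p,Cr)}|Rm|^{n/2}dV_g\Big\}.
\end{align*}
\end{theorem}

The integral versions of Bishop's inequality due to Gallot \cite{Gallot} and Petersen and Wei \cite{PW} need an exponent larger than $n/2$. Assuming $Ric_-\in L^{n/2}\cap L^q$ with $q>n/2$, Carron \cite{Carron2} obtained the bound $Cr^n(\log r)^{n/2-1}$. He also showed that the logarithm cannot be removed from this estimate, even if one controls the negative part of the sectional curvature. So it is essential that Theorem \ref{volume} involves the whole curvature tensor. The theorem also shows that the volume growth hypothesis in the gap theorem of Lee and Lee \cite{LL} is redundant, which answers a question raised there.

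With no equation there is no pointwise curvature decay, so we describe the ends in terms of distance and measure. An end is \emph{weakly ALE} with group $\Gamma$ if it has a neighborhood $E$ with compact boundary, diffeomorphic to $(\mathbf{R}^n\setminus\overline B)/\Gamma$, such that $(\overline E,r^{-1}d_g,r^{-n}dV_g)$ converges to the flat cone $\mathbf{R}^n/\Gamma$ in the pointed measured Gromov--Hausdorff sense as $r\to\infty$. The base point is fixed in $\overline E$ and converges to the vertex.

\begin{theorem}\label{ends}
Let $(X,g)$ be complete and noncompact, of dimension $n\ge3$, and assume either
\begin{align*}
\mathrm{(A)}\ \int_X|Rm|^{n/2}dV_g<\infty\qquad\text{or}\qquad \mathrm{(B)}\ |Rm|=o(r^{-2}).
\end{align*}
Then
\begin{align}\label{avr}
\lim_{r\to\infty}\frac{Vol(B(p,r))}{\omega_nr^n}=\sum_E\frac1{|\Gamma_E|}<\infty,
\end{align}
where $E$ runs over the weakly ALE ends of $X$. If (\ref{thick}) holds, then finitely many weakly ALE ends cover the complement of a compact set.
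\end{theorem}

Case (B) shows that for $n\ge3$ the hypothesis $b_1(X)<\infty$ in \cite[Theorem 1.2]{TV1} follows from the other hypotheses, so that it can be removed, as was expected there. This was known under the Sobolev inequality together with $Ric_-\in L^{n/2}$ \cite{TV2}, or with a Euclidean upper volume bound assumed in advance \cite{Lott}.

\begin{remark}
Without (\ref{thick}) there may be other ends, which we do not classify, and the sum in (\ref{avr}) may have infinitely many terms. See Section \ref{examples}.
\end{remark}

The paper is organized as follows. In Section \ref{local} we use the Ricci flow to replace $g$ by a nearby metric whose curvature is small at the scale where $\int|Rm|^{n/2}$ first becomes comparable to the volume ratio. Smoothing of this kind was developed in \cite{CCL,CHL,LL} under a Sobolev or entropy bound. A new monotone quantity lets us do without one. Section \ref{growth} contains the volume estimate. As in \cite{TV1}, near equality in area comparison forces an annulus to be nearly conical. The new point is that the small gains of area allowed by the curvature cannot accumulate. On conical regions the area is pinned by the fundamental group, and elsewhere the gains are outweighed by a definite loss. The division into necks and their complement is in the spirit of \cite{AC}. Theorems \ref{volume} and \ref{ends} are proved in Section \ref{ale}, and Theorem \ref{bach} in Section \ref{crit}.

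Below, $C$ and $c$ are positive constants depending only on $n$, unless another dependence is displayed. We write $V_g$ for the Riemannian measure and
\begin{align*}
\E(U)=\int_U|Rm_g|^{n/2}dV_g .
\end{align*}

\section{Local regularity}\label{local}

The aim of this section is the following smoothing theorem.

\begin{theorem}\label{smooth}
For $n\ge3$ and $0<\beta<10^{-3}$ there is $\epsilon>0$ with the following property. Let $(X^n,g)$ be complete, let $\sigma>0$ be a $1$-Lipschitz function, and suppose that
\begin{align}\label{good}
\E(B(x,s))\le\epsilon s^{-n}V_g(B(x,s))\quad\text{whenever }s<\sigma(x)/2 .
\end{align}
Then there is a complete metric $h$ on $X$ such that, for all $x,y\in X$,
\begin{align}
|Rm_h|&\le\beta\sigma^{-2},\label{s1}\\
|d_h(x,y)-d_g(x,y)|&\le\beta\big(d_g(x,y)+\sigma(x)\big),\label{s2}\\
|V_h-V_g|(B)&\le\beta V_h(B),\qquad B=B_h(x,\sigma(x)/200).\label{s3}
\end{align}
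\end{theorem}

Here $|V_h-V_g|$ is the total variation measure.

\subsection{Preliminaries}
For a Ricci flow $g(s)$ we write $B_s,d_s,V_s$ for balls, distance and measure, and $f=|Rm|$. Besides Shi's local derivative estimates \cite[Chapter 3]{MT}, we use two known facts.

(I) (Hochard; see \cite[Proposition 4.2]{LT}.) If $(N,g_0)$, not necessarily complete, has $|Rm|\le\varrho^{-2}$, there is a Ricci flow on $N\times[0,c\varrho^2]$ with $f\le C\varrho^{-2}$ whose initial metric equals $g_0$ on $\{x:B(x,\varrho)\Subset N\}$.

(II) (\cite[Corollary 3.3]{ST}.) If $\alpha=\alpha(n)$ is small, and $sf\le\alpha$ on a relatively compact ball $B_0(y,a)$, then $B_s(y,a-\sqrt s)\subset B_{s'}(y,a-\sqrt{s'})$ for $s'\le s$.

We also need a mollifier which ignores the injectivity radius, as in \cite{CG}. Fix a smooth bump function $k\ge0$, supported in $[0,1)$ and equal to $1$ near $0$. If $|Rm|\le(10\lambda)^{-2}$ on $B(y,10\lambda)$, let $M_\lambda w(y)$ be the average of $w\circ\exp_y$ with respect to the measure $k(|v|/\lambda)\exp_y^*dV$ on $T_yX$. In the pulled back metric on $T_yX$ this operator has the normalized kernel $k(d(\cdot,\cdot)/\lambda)$. So $M_\lambda w$ is smooth, and Hessian comparison gives $|\nabla^iM_\lambda w|\le C\lambda^{-i}\sup|w|$ for $i\le2$.

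\subsection{A monotone quantity}
In the next two lemmas $g(s)$, $0\le s\le t$, is a Ricci flow on a neighborhood of a compact ball $\overline{B_0(y,r)}$, with
\begin{align*}
g(0)=g,\qquad r=K\sqrt t,\qquad sf\le\alpha .
\end{align*}
Here $\alpha=\alpha(n)$ is small and $K\ge K_0(n)$ is large. Put $\E_0=\E(B_0(y,r))$.

\begin{lemma}\label{energy}
There is $C_1=C_1(n)\ge1$ such that for $0<s\le t$,
\begin{gather}
\int_{B_s(y,r/2)\cap\{f\ge C_1s/r^4\}}f^{n/2}dV_s\le4\E_0,\label{en1}\\
f(y,s)\le Csr^{-4}+C\sup_{B_0(y,r)}|Rm_g| .\label{en2}
\end{gather}
\end{lemma}

\begin{proof}
Where $f>0$ it is smooth and $(\partial_s-\Delta)f\le Cf^2$. Put
\begin{align*}
H=f^{n/2}\big(1-\sqrt{sf}\,\big).
\end{align*}
For $sf\le\alpha$ we have $\frac12f^{n/2}\le H\le f^{n/2}$. Also $H$ is an increasing function of $f$, and it is convex because $n>2$. Hence
\begin{align}\label{sub}
(\partial_s-\Delta)H\le\Big(C-\frac1{2\sqrt{sf}}\Big)f^{n/2+1}\le-|\scal|H .
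\end{align}

To localize, put
\begin{align*}
\ell=\sqrt{d_s(y,\cdot)^2+s}+5n\sqrt s,\qquad W=\{r-\ell>4n\sqrt s\}.
\end{align*}
By (II) the time slices of $W$ are relatively compact in $B_0(y,r)$ for $s>0$, and $\partial_sd_s\ge-1/(2\sqrt s)$ on $W$. Laplacian comparison gives $\Delta\ell\le2n/\sqrt s$. Thus $(\partial_s-\Delta)\ell\ge0$ in the sense of distributions, and $|\nabla\ell|\le1$. The function
\begin{align*}
b=(4n)^{2n}s^{n/2}(r-\ell)^{-2n}
\end{align*}
therefore satisfies on $W$
\begin{align*}
(\partial_s-\Delta)b\ge b\Big(\frac n{2s}-\frac{2n(2n+1)}{(r-\ell)^2}\Big)\ge0 .
\end{align*}
On the lateral boundary of $W$ we have $b=s^{-n/2}>H$. So $(H-b)_+$, extended by zero outside $W$, is Lipschitz with compact support for $s>0$. By (\ref{sub}), Kato's inequality and $\partial_sdV_s=-\scal\,dV_s$, its integral is nonincreasing in $s$. Letting $s\to0$, we see that this integral is at most $\E_0$.

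For $K$ large, $B_s(y,r/2)$ lies in $W$, and $b\le C(s/r^4)^{n/2}$ on it. This gives (\ref{en1}). The same argument applied to $H-b-\sup_{B_0(y,r)}|Rm_g|^{n/2}$ gives (\ref{en2}).
\end{proof}

\subsection{Distances and volumes}
Write $\theta(z,s)=s^{-n/2}V_s(B_s(z,\sqrt s))$.

\begin{lemma}\label{apriori}
Suppose also that $\E_0\le K^{-12n}\theta(z,t)$ for all $z\in B_0(y,r/2)$. Then

\emph{(i)} $sf(y,s)\le K^{-3}$ for $t/4\le s\le t$;

\emph{(ii)} $|d_t(y,z)-d_0(y,z)|\le K^{-2}\sqrt t$ if either distance is less than $r/4$;

\emph{(iii)} $|V_t-V_0|(B)\le K^{-2}V_t(B)$ for $B=B_t(y,\sqrt t)$.
\end{lemma}

\begin{proof}
For $s\le s'\le4s$ the metrics $g(s)$ and $g(s')$ are $(1+C\alpha)$-bi-Lipschitz. So the Bishop--Gromov inequality gives $\theta(z,s')\le(1+C\alpha)\theta(z,s)$. For small $\alpha$, iteration yields
\begin{align*}
\theta(z,s)\ge\tfrac12(s/t)^{1/8}\theta_0,\qquad\theta_0=\inf_{B_0(y,r/2)}\theta(\cdot,t)>0,
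\end{align*}
for $z\in B_0(y,r/2)$ and $s\le t$. Put
\begin{align*}
a(s)=2C_1K^{-4}(s/t)^{1/(12n)},\qquad A_s=\{z\in B_s(y,r/3):sf(z,s)\ge a(s)\}.
\end{align*}
Let $z\in A_s$. Shi's estimate $|\nabla Rm|\le Cs^{-3/2}$ shows that $sf\ge a(s)/2\ge C_1s^2/r^4$ on $B_s(z,c\,a(s)\sqrt s)$. By Bishop--Gromov, this ball contributes at least
\begin{align*}
c\,a(s)^{3n/2}\theta(z,s)\ge cK^{-6n}(s/t)^{1/4}\theta_0
\end{align*}
to the integral in (\ref{en1}). Taking a maximal disjoint family of such balls, we cover $A_s$ by at most $N(s)=CK^{-6n}(t/s)^{1/4}$ balls of radius $\sqrt s$. For $s\ge t/4$ we have $N(s)<1$, so $A_s$ is empty. This proves (i).

A minimizing $g(s)$-geodesic $\gamma$ from $y$ of length less than $r/3$ meets each of the covering balls in length at most $2\sqrt s$. Hence
\begin{align*}
\int_\gamma f\le\frac{a(s)r+2N(s)\sqrt s}{s}.
\end{align*}
The integral of the right side over $(0,t)$ is at most $CK^{-3}\sqrt t$. This bounds, up to a factor $C$, the variation of $s\mapsto d_s(y,z)$ on any interval where $d_s(y,z)<r/3$. So (ii) follows by continuity.

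Finally let $v(s)=V_s(B)$ and $v^*=\max v$. By (II), $B\subset B_s(y,r/2)$. Since $\E_0\le K^{-12n}t^{-n/2}v^*$, H\"older's inequality and (\ref{en1}) give
\begin{align*}
\int_Bf\,dV_s\le C_1sr^{-4}v(s)+(4\E_0)^{2/n}v(s)^{1-2/n}\le CK^{-4}t^{-1}v^* .
\end{align*}
Thus $|V_t-V_s|(B)\le CK^{-4}v^*$ for all $s\le t$. It follows that $v^*\le2v(t)$, and (iii) holds.
\end{proof}

\subsection{Completion of proof}
We extend the flow step by step on shrinking domains, following the method of Hochard and of Simon and Topping, as presented in \cite{LT}. Fix $K$ large, depending on $\beta$. For $k\in\mathbf{Z}$ put
\begin{align*}
t_k=4^k,\qquad r_k=K\sqrt{t_k},\qquad U_k(m)=\{\sigma>mr_k\}.
\end{align*}
We claim that, if $\epsilon=\epsilon(n,K)$ is small, there is a Ricci flow starting from $g$ on $\bigcup_kU_k(10)\times[0,t_k]$, with $sf\le\alpha$, such that (i)--(iii) hold with $t=t_k$ at every $y\in U_k(11)$.

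First replace $\sigma$ by $\min\{\sigma,(j-d_g(p,\cdot))_+\}$, which has compact support and still satisfies (\ref{good}). By (I) there is a flow for a short time near this support. By smoothness, the claim holds for all sufficiently negative $k$.

Suppose that it holds up to $k$. By (i), we may apply (I) to $(U_k(11),g(t_k))$ with $\varrho=C\sqrt{t_k}$. We choose $C$ so large that the new flow runs for time $3t_k$ with $f\le\alpha/(4t_k)$. By (II), this extends our flow to $U_k(12)\times[0,t_{k+1}]$, which contains $U_{k+1}(10)\times[0,t_{k+1}]$.

Let $y\in U_{k+1}(11)=U_k(22)$ and $z\in B_0(y,r_k)$. Cutting $g$-geodesics from $z$ into pieces of length at most $r_k/5$ and applying (ii), we find
\begin{align*}
B_0(y,r_{k+1})\subset B_{t_k}(z,4r_k).
\end{align*}
By (II), $B_{t_k}(z,5r_k)\subset U_k(15)$. Cover $B_{t_k}(z,4r_k)$ by $g(t_k)$-balls of radius $\sqrt{t_k}$. Then (iii) and Bishop--Gromov give
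\begin{align*}
V_0(B_0(y,r_{k+1}))\le C(K)\,t_k^{n/2}\theta(z,t_k)\le C(K)\,t_k^{n/2}\theta(z,t_{k+1}).
\end{align*}
By (\ref{good}), $\E(B_0(y,r_{k+1}))\le C(K)\epsilon\,\theta(z,t_{k+1})$. For small $\epsilon$, Lemma \ref{apriori} applies with $t=t_{k+1}$ and completes the induction.

Now let $j\to\infty$. By (\ref{en2}) and the bound $sf\le\alpha$, the curvature is locally bounded up to $s=0$, uniformly in $j$. So are its derivatives, by the form of Shi's estimates with smooth initial data. A subsequence of the flows converges smoothly, and the claim follows.

Let $\zeta_k$ be the mollification of the characteristic function of $U_k(15)$, in the metric $g(t_k)$, with $\lambda=\sqrt{t_k}$. It equals $1$ on $U_k(16)$ and $0$ off $U_k(14)$. Define
\begin{align*}
h=\sum_k(\zeta_k-\zeta_{k+1})\,g(t_k).
\end{align*}
On $\{14r_k\le\sigma\le28r_k\}$ this is $g(t_{k-1})+\zeta_k\big(g(t_k)-g(t_{k-1})\big)$. By (i), for $k$ and $k-1$, and Shi's estimates, we have on $U_k(12)$
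\begin{align*}
|\nabla^i(g(t_k)-g(t_{k-1}))|\le CK^{-3}t_k^{-i/2},\qquad i\le2 .
\end{align*}
Hence $|Rm_h|\le CK^{-3}t_k^{-1}\le CK^{-1}\sigma^{-2}$ on $\{14r_k\le\sigma\le28r_k\}$, which is (\ref{s1}).

Also $h=(1+O(K^{-3}))g(t_k)$ on $\{13r_k\le\sigma\le30r_k\}$. So (iii) and a covering of bounded overlap give (\ref{s3}). By (ii),
\begin{align*}
|d_h(y,z)-d_g(y,z)|\le CK^{-3}\sigma(y)
\end{align*}
whenever either distance is at most $\sigma(y)/200$. Cut a curve ending at $x$ into pieces of length $\sigma/200$, with $\sigma$ evaluated at the start of each piece and the last piece possibly shorter. Summing over the pieces, first for $g$ and then for $h$, gives (\ref{s2}). In particular $h$ is complete. This proves Theorem \ref{smooth}.

\section{Volume growth}\label{growth}

In this section $(X,h)$ is complete of dimension $n\ge3$, $\rho>0$ is a $1$-Lipschitz function, and $Z\subset X$ is closed. We assume that
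\begin{gather}
|Rm_h|\le\eta\rho^{-2},\label{h1}\\
\text{each $x\in X$ has some $y\in Z$ with }\rho(x)=\rho(y)+d_h(x,y).\label{h2}
\end{gather}
Let $\td$, $\tB$ and $\mu=\rho^{-n}dV_h$ be the distance, balls and measure of the complete metric $\tilde h=\rho^{-2}h$. The open $\td$-neighborhood of radius $a$ of a set $A$ is written $A^{+a}$. The function $\log\rho$ is $1$-Lipschitz for $\td$, and it is an arclength parameter on the segments in (\ref{h2}). Gradients and Hessians refer to $h$.

\begin{theorem}\label{main}
For $0<\delta\le\delta_0(n)$ there are $\eta\le\delta$ and $C_\delta$, depending only on $n$ and $\delta$, such that (\ref{h1}) and (\ref{h2}) imply
\begin{align}\label{m1}
V_h\big(\{2\rho+d_h(p,\cdot)<R\}\big)\le C_\delta R^n\mu\big((Z\cap B_h(p,C_\delta R))^{+1}\big)
\end{align}
for all $p$ and $R$. Moreover, the complement $\cB$ of the union of the $\delta$-necks, defined in Section \ref{necks}, satisfies
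\begin{align}\label{m2}
\mu(\cB^{+2})\le C_\delta\,\mu(Z^{+1}).
\end{align}
\end{theorem}

\subsection{Area comparison}
Bishop--Gromov applies on each ball $B_h(x,\rho(x)/2)$. By chaining,
\begin{align}\label{doubling}
\mu(\tB(x,a))\le C(a,a')\,\mu(\tB(x,a'))\quad\text{for all }a,a'>0 .
\end{align}
By Fubini's theorem, every Borel measure $m$ then satisfies
\begin{align}\label{average}
\int_X\frac{m(\tB(x,a))}{\mu(\tB(x,a))}\,d\mu(x)\le C(a)\,m(X).
\end{align}
In particular $\mu(A^{+a})\le C(a)\mu(A^{+1})$ for every set $A$.

Let $S=\{\td(\cdot,Z)\le\log(1/\eta)\}$. If $x\notin S$, the segment in (\ref{h2}) has an interior point $y'$ with $\rho(y')=\eta\rho(x)$. The function $\rho(y')+d_h(y',\cdot)$ is smooth near $x$ and touches $\rho$ from above there. By (\ref{h1}), $(1+\eta)/(\rho-\rho(y'))$ is a supersolution of the Riccati equation along the segment. So $u=\rho^2/2$ satisfies
\begin{align}\label{hess}
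\nabla^2u\le(1+3\eta)h\quad\text{on }X\setminus S
\end{align}
in the barrier sense. Thus $u$ is locally semiconcave on $X\setminus S$, and $|\nabla\rho|=1$ almost everywhere there. For Lipschitz $\psi$ with compact support in $X\setminus S$, put
\begin{align*}
D(\psi)=\int\rho\langle\nabla\psi,\nabla\rho\rangle\,d\mu .
\end{align*}
Integration by parts gives
\begin{align}\label{defect}
D(\psi)=\int\psi\,d\nu-3n\eta\int\psi\,d\mu,
\end{align}
where $\nu=\rho^{-n}\big(n(1+3\eta)-\Delta u\big)$ is a nonnegative measure on $X\setminus S$. It records the loss in area comparison, including the loss at the cut locus.

Let $N\subset X\setminus S$ be an open set which $\log\rho$ maps properly onto an interval. By the coarea formula, $\log\rho$ pushes $\mu|_N$ forward to $F(t)dt$, where $F(t)$ is $e^{(1-n)t}$ times the area of $N\cap\{\rho=e^t\}$. If $\nu_*$ is the push-forward of $\nu|_N$, then
\begin{align}\label{flux}
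D(\varphi(\log\rho))=\int\varphi'F\,dt,\qquad dF=3n\eta F\,dt-\nu_* .
\end{align}
We take $F$ to be right continuous.

\subsection{Selection of necks}\label{necks}

\begin{definition}
A point $x$ is a $\delta$-neck point if $\td(x,S)>10$ and
\begin{align*}
\nu\big(\overline{\tB(x,10)}\big)<\delta\,\mu(\tB(x,10)).
\end{align*}
\end{definition}

These points form an open set. We write $\Psi$ for quantities which depend only on $n$ and $\delta$ and tend to $0$ with $\delta$.

\begin{lemma}\label{neck}
Let $\eta\le\delta\le\delta_0$, let $x$ be a $\delta$-neck point, and scale so that $\rho(x)=1$. Then a neighborhood of $x$ is diffeomorphic to $\Sigma\times(-3,3)$, with $x\in\Sigma\times\{0\}$, where $(\Sigma,h_\Sigma)$ is a closed connected manifold of sectional curvature $1+O(\Psi)$. In these coordinates
\begin{align*}
\tilde h=(1+O(\Psi))(dt^2+h_\Sigma),\qquad\|\log\rho-t\|_{C^{0,1}}=O(\Psi).
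\end{align*}
On the part $N$ of this neighborhood where $|\log\rho|<2$,
\begin{align*}
F=(1+O(\Psi))F_0,\qquad F_0=n\omega_n/|\pi_1(\Sigma)| .
\end{align*}
\end{lemma}

\begin{proof}
Let $y\in\tB(x,9)$. Lift $h$, $u$ and $\nu$ by $\exp_y$ to the ball of radius $\rho(y)/2$ in $T_yX$. Suppose that $y$ has $q$ preimages within radius $\rho(y)/4$. By lifting short geodesics, as in \cite{CGT}, each point of $B_h(y,\rho(y)/8)$ has at most $q$ preimages within radius $\rho(y)/8$, and at least $q$ within radius $3\rho(y)/8$. Hence $q\,\mu(B_h(y,\rho(y)/8))\le C$. By (\ref{doubling}), the lift of $\nu$ gives mass at most $C\delta$ to the ball of radius $\rho(y)/8$.

Consider any sequence of such lifts with $\delta\to0$. In harmonic coordinates the metrics converge in $C^{1,1/2}$ to the Euclidean metric. A subsequence of the lifts of $u$ converges uniformly, and the limit satisfies $\nabla^2u\le I$ and $\Delta u=n$. So $\nabla^2u=I$. By semiconcavity the gradients converge locally uniformly, so $|\nabla u|^2=2u$ and the limit is $|z-z_0|^2/2$.

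Take $\lambda=e^{-20}$. Euclidean mollification adds a fixed constant $c_0$ to $|z-z_0|^2/2$. By Hessian comparison, the kernels of $M_\lambda$ converge to the Euclidean kernel together with two derivatives in the first variable. Therefore $\bar u=M_\lambda u-c_0$ satisfies
\begin{align}\label{close}
|\bar u-u|+|\nabla\bar u-\nabla u|+|\nabla^2\bar u-h|\le\Psi\quad\text{a.e. on }\tB(x,9).
\end{align}

Let $\Sigma$ be the component through $x$ of the level set of $\bar u$ in $\tB(x,9)$. By the Gauss equation its sectional curvature is $1+O(\Psi)$. Since $\dim\Sigma\ge2$, Myers' argument shows that minimizing geodesics of $\Sigma$ from $x$ have length at most $\pi+\Psi$. They cannot reach $\partial\tB(x,9)$, so $\Sigma$ is closed, with finite fundamental group. The flow of $2\bar u\nabla\bar u/|\nabla\bar u|^2$ for times $|t|<3$ stays in $\tB(x,7)$. By (\ref{close}) it gives the required coordinates.

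By Klingenberg's estimate, the universal cover of $\Sigma$ has injectivity radius at least $\pi-\Psi$. Volume comparison from both sides then shows that $\Sigma$ has volume $(1+O(\Psi))F_0$. Hence $\mu(N)=(4+O(\Psi))F_0$. By (\ref{flux}) and (\ref{doubling}), the oscillation of $F$ is at most $3n\eta\mu(N)+\nu(N)\le C\delta F_0$. The last assertion follows.
\end{proof}

By a \emph{level} we mean a connected component of a level set of $\rho$. Let $\cN$ be the union of the levels which contain a $\delta$-neck point, and let $\cB=X\setminus\cN$. By Lemma \ref{neck}, $\cN$ is open and disjoint from $S$, and its levels are locally Lipschitz graphs over $\Sigma$. So each component of $\cN$ is homeomorphic to a product $\Sigma\times(a,b)$, with $\log\rho$ as second coordinate. We call these components the \emph{$\delta$-necks}.

The number $F_0$ is a topological invariant of the levels, so it is constant along a neck. We take $\delta_0$ so small that the following hold on every neck: $F_0/2\le F\le2F_0$; levels have $\td$-diameter at most $4$; and each point of level $t$ is within $\td$-distance $2|t-t'|$ of level $t'$.

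The next lemma says that $F$ cannot drift upward, however long the neck is. It is important that $\gamma$ may be much smaller than $\delta$.

\begin{lemma}\label{drift}
Let $\gamma>0$. If $\eta\le\delta$ is small enough in terms of $n$ and $\gamma$, then on every $\delta$-neck
\begin{align*}
F(t_2)\le F(t_1)+\gamma F_0\quad\text{for }t_1<t_2 .
\end{align*}
Hence $\int\varphi'F\,dt\ge-\gamma F_0\int|\varphi'|\,dt$ for Lipschitz $\varphi\ge0$ with compact support in $(a,b)$.
\end{lemma}

\begin{proof}
If the first inequality fails, there is a value $v$ with
\begin{align*}
F(t_1)+\gamma F_0/4<v<F(t_2),\qquad|v-F_0|\ge\gamma F_0/4 .
\end{align*}
Let $t_*=\inf\{t>t_1:F(t)>v\}$. By (\ref{flux}), $F(t')\le F(t)+6n\eta F_0(t'-t)$ for $t<t'$. So $t_*-t_1>30$ for small $\eta$, and
\begin{align*}
v-C\eta F_0\le F\le v\quad\text{on }J=(t_*-30,t_*).
\end{align*}
By (\ref{flux}) again, $\nu_*(J)\le C\eta F_0$. So the points of level $t_*-15$ are $C\eta$-neck points. Lemma \ref{neck}, with $C\eta$ in place of $\delta$, now contradicts $|v-F_0|\ge\gamma F_0/4$ when $\eta$ is small.

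For the last assertion, note that $F^-(t)=\inf_{t'\le t}F(t')$ is nonincreasing. Thus $\int\varphi'F^-dt\ge0$, while $0\le F-F^-\le\gamma F_0$.
\end{proof}

\subsection{The flux inequality}

\begin{proposition}\label{ledger}
Let $\delta\le\delta_0$, and let $\eta$ be small enough in terms of $n$ and $\delta$. Let $\psi\ge0$ be Lipschitz with compact support in $X\setminus S$, and let $G(x)$ be the essential supremum of $\rho|\nabla\psi|$ on $\tB(x,30)$. Then
\begin{align*}
D(\psi)\ge c\,\delta\int_{\cB^{+2}}\psi\,d\mu-\delta\int_XG\,d\mu .
\end{align*}
\end{proposition}

\begin{proof}
Put
\begin{align*}
\phi=\psi\min\{1,(\td(\cdot,\cB)-11)_+\},\qquad Q=6G+\psi\,\mathbf{1}_{\cB^{+17}} .
\end{align*}
Then $\rho|\nabla\phi|\le Q(x)$ almost everywhere on $\tB(x,5)$. Let $\underline\phi$ be $0$ on $\cB$, and on each level in $\cN$ let it be the minimum of $\phi$ over that level. This function is Lipschitz, has compact support in $\cN$, and vanishes on $\cB^{+11}$. On each neck it is a function of $t=\log\rho$, and
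\begin{align*}
|\underline\phi'|\le2Q,\qquad0\le\psi-\underline\phi\le5Q .
\end{align*}
By Lemma \ref{drift} and $F_0\le2F$, we have $D(\underline\phi)\ge-4\gamma\int Q\,d\mu$. Let $m$ be the restriction of $\psi\nu$ to $\cB^{+11}$. Applying (\ref{defect}) to $\psi-\underline\phi$, we obtain
\begin{align}\label{l1}
D(\psi)\ge m(X)-(4\gamma+15n\eta)\int Q\,d\mu .
\end{align}

If $x\in\cB^{+17}$, choose $y\in\cB$ with $\td(x,y)<17$. Since $y$ is not a $\delta$-neck point, either $\psi$ vanishes somewhere in $\overline{\tB(y,10)}$, or this ball has $\nu$-measure at least $\delta\mu(\tB(y,10))$. In both cases
\begin{align*}
\psi(x)\le28G(x)+\frac C\delta\,\frac{m(\tB(x,28))}{\mu(\tB(x,28))}.
\end{align*}
By (\ref{average}), $\int Q\,d\mu\le C_2\big(\int G\,d\mu+\delta^{-1}m(X)\big)$ with $C_2=C_2(n)$. Choose $\gamma$, and then $\eta$, so that $4\gamma+15n\eta\le\delta/(2C_2)$. Then (\ref{l1}) gives
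\begin{align*}
D(\psi)\ge\frac\delta{2C_2}\int Q\,d\mu-\delta\int G\,d\mu,
\end{align*}
and the proposition follows.
\end{proof}

\subsection{Completion of proof}
Write $d=d_h(p,\cdot)$, and put
\begin{align*}
\Omega=\{2\rho+d<R\},\qquad w=\frac\rho{R-d},\qquad T=\Omega\cap S^{+2}.
\end{align*}
The set $\Omega$ is bounded, and $w<1/2$ on it. We apply Proposition \ref{ledger} to
\begin{align*}
\psi=(1-2w)\,\mathbf{1}_\Omega\cdot\min\{1,(\td(\cdot,S)-1)_+\}.
\end{align*}
Since $\rho\nabla w=w\nabla\rho+w^2\nabla d$, we have $\rho\langle\nabla w,\nabla\rho\rangle\ge w/2$ on $\Omega\setminus S$. Hence
\begin{align}\label{out}
D(\psi)\le-\int_\Omega w\,d\mu+2\mu(T),\qquad\rho|\nabla\psi|\le3w\mathbf{1}_\Omega+\mathbf{1}_T .
\end{align}

We next estimate $G$. If $z\in\Omega\setminus S$, follow the segment in (\ref{h2}) back to the point $z'$ with $\rho(z')=\rho(z)/e$. This lowers $2\rho+d$ by at least $(1-1/e)\rho(z)$. So $\tB(z',1/10)\subset\Omega$, and $w\ge c\,w(z)$ on this ball. It follows from (\ref{doubling}) that for $x\notin T^{+30}$,
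\begin{align*}
G(x)\le\frac C{\mu(\tB(x,32))}\int_{\Omega\cap\tB(x,32)}w\,d\mu .
\end{align*}
Also $G\le3$ everywhere. By (\ref{average}),
\begin{align*}
\int G\,d\mu\le C_3\int_\Omega w\,d\mu+3\mu(T^{+30}),\qquad C_3=C_3(n).
\end{align*}
Take $\delta_0\le1/(2C_3)$. Proposition \ref{ledger} and (\ref{out}) then give
\begin{align*}
\frac12\int_\Omega w\,d\mu+c\,\delta\int_{\cB^{+2}}\psi\,d\mu\le C\mu(T^{+30})\le C_\delta\,\mu\big((Z\cap B_h(p,C_\delta R))^{+1}\big).
\end{align*}
For the last inequality we used that $T$ lies within $\td$-distance $\log(1/\eta)+2$ of $Z$, and that $\Omega^{+a}\subset B_h(p,e^aR)$.

On $\Omega$ we have $dV_h\le R^nw\,d\mu$, which proves (\ref{m1}). As $R\to\infty$, $\psi$ increases to $1$ outside $S^{+2}$. Since $\mu(S^{+2})\le C_\delta\mu(Z^{+1})$, this proves (\ref{m2}), and with it Theorem \ref{main}.

\section{Asymptotically locally Euclidean ends}\label{ale}

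\subsection{The curvature scale}\label{scale}
Let $(X,g)$ be complete. Given $\delta\le\delta_0$, take $\eta$ from Theorem \ref{main}. Take $\beta<\min\{\eta/4,10^{-3}\}$, and take $\epsilon$ from Theorem \ref{smooth}. Both $\beta$ and $\epsilon$ may be chosen as small as we like. Fix $s_0>0$. Call a pair $(y,s)$ \emph{marked} if $(y,s)=(p,s_0)$, or if
\begin{align}\label{marked}
\E(B_g(y,s))\ge\epsilon s^{-n}V_g(B_g(y,s)).
\end{align}
The marked pairs form a closed subset of $X\times(0,\infty)$, and (\ref{marked}) fails for small $s$, locally uniformly in $y$. So
\begin{align*}
\sigma(x)=\min\{d_g(x,y)+2s:(y,s)\text{ marked}\}
\end{align*}
is a positive $1$-Lipschitz function, and it satisfies (\ref{good}). Let $h$ be the metric given by Theorem \ref{smooth}.

The set $Z=\{y:(y,\sigma(y)/2)\text{ is marked}\}$ is closed. A minimizing pair in the definition of $\sigma(x)$ has $\sigma(y)=2s$, so $\sigma(x)=\min_{y\in Z}(d_g(x,y)+\sigma(y))$. Define
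\begin{align*}
\rho(x)=\min_{y\in Z}\big(d_h(x,y)+\sigma(y)\big).
\end{align*}
By (\ref{s2}), $|\rho-\sigma|\le\beta\sigma$. Thus (\ref{h1}) and (\ref{h2}) hold. From (\ref{s3}) and a covering of bounded overlap, every Borel set $A$ satisfies
\begin{align}\label{compare}
V_g(A)\le CV_h(A^{+1}),\qquad V_h(A)\le CV_g(A^{+1}).
\end{align}

Suppose that $y\in Z$ and that $(y,\sigma(y)/2)$ satisfies (\ref{marked}). Since
\begin{align*}
B_h(y,\sigma(y)/200)\subset B_g(y,\sigma(y)/2)\subset\tB(y,1),
\end{align*}
(\ref{s3}) and (\ref{doubling}) give $\E(\tB(y,1))\ge c\,\epsilon\,\mu(\tB(y,1))$. By (\ref{average}), any set $Y$ of such points satisfies
\begin{align}\label{source}
\mu(Y^{+1})\le C\epsilon^{-1}\E(Y^{+1}).
\end{align}
This applies to all points of $Z$, except possibly to $p$ when $\sigma(p)=2s_0$.

\subsection{Proof of Theorem \ref{volume}}\label{proofvol}
Take $\delta=\delta_0$ and $s_0=200r$, so that $\sigma(p)\le400r$.

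Suppose first that $\sigma(p)=400r$. By (\ref{s2}), $B_g(p,r)\subset B_h(p,(1+401\beta)r)$. By (\ref{s1}), $|Rm_h|\le C\beta r^{-2}$ on $B_h(p,2r)$. Bishop's inequality and (\ref{s3}) give
\begin{align*}
V_g(B_g(p,r))\le(1+C\beta)\omega_nr^n,
\end{align*}
which suffices if $C\beta\le\kappa$.

Suppose now that $\sigma(p)<400r$. Then (\ref{source}) applies to every subset of $Z$. Also $B_g(p,r)^{+1}\subset\{2\rho+d_h(p,\cdot)<Cr\}$. Combining (\ref{compare}), (\ref{m1}), (\ref{source}) and (\ref{s2}), we get
\begin{align}\label{second}
V_g(B_g(p,r))\le C'r^n\E(B_g(p,C'r)),\qquad C'=C'(n,\epsilon).
\end{align}
This proves the theorem.

\subsection{Proof of Theorem \ref{ends}}
Fix $\delta\le\delta_0$. In case (A) use the construction of Section \ref{scale} with $s_0=1$. Then $\mu(Z^{+1})<\infty$ by (\ref{source}).

In case (B) take $h=g$, $Z=\overline{B(p,R_0)}$ and $\rho=s_0+d(\cdot,Z)$. Choose $R_0$ so that $|Rm|\le\eta r^{-2}$ outside $Z$, and then $s_0\le R_0$ so that $s_0^2|Rm|\le\eta$ on $Z$. Then (\ref{h1}) and (\ref{h2}) hold, and again $\mu(Z^{+1})<\infty$. In both cases (\ref{m2}) gives $\mu(\cB^{+2})<\infty$.

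\emph{Step 1: the infinite necks carry the volume.}
Starting from a point of a neck $\Sigma\times(a,b)$, follow the segment in (\ref{h2}) backward. It ends in $Z\subset\cB$, and it can leave the neck only at level $a$. Hence $a>-\infty$, and the part of the neck with $t<a+2$ lies in $\cB^{+2}$. Let $\cN_j=\Sigma_j\times(a_j,b_j)$ be the necks of length greater than $2$, with constants $F_{0,j}$. Then
\begin{align*}
\sum_jF_{0,j}\le\mu(\cB^{+2})<\infty .
\end{align*}

A neck with $b_j=\infty$ will be called infinite. Its tail $\Sigma_j\times[t,\infty)$ is closed with compact boundary, so it is a neighborhood of an isolated end. The backward segments also show that $|\rho-d_h(p,\cdot)|$ is bounded on it. By (\ref{compare}), its intersection with $B_g(p,r)$ has $g$-volume at least $cF_{0,j}r^n$ for large $r$.

Let $J$ be a finite set of infinite necks, and let $X_J$ be the complement of their union. Then $X_J^{+1}\subset\cB^{+2}\cup\bigcup_{j\notin J}\cN_j$. For large $r$ we have $\rho\le Cr$ on $B_g(p,r)^{+1}$, so (\ref{compare}) gives
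\begin{align*}
\frac{V_g(X_J\cap B_g(p,r))}{r^n}\le{}&C\int_{\cB^{+2}}\min\{1,\rho/r\}^nd\mu\\
&+C\sum_{j\notin J}F_{0,j}\min\{1,e^{b_j}/r\}^n .
\end{align*}
By dominated convergence,
\begin{align}\label{rest}
\limsup_{r\to\infty}\frac{V_g(X_J\cap B_g(p,r))}{r^n}\le C\sum_{j\notin J,\ b_j=\infty}F_{0,j},
\end{align}
and the right side is as small as we wish for suitable $J$.

It follows that the ends defined by infinite necks are exactly the isolated ends $E$ with $\limsup r^{-n}V_g(E\cap B_g(p,r))>0$. This description does not involve $\delta$. So each such end is an infinite $\delta$-neck for \emph{every} $\delta\le\delta_0$. Every weakly ALE end is of this kind.

\emph{Step 2: each such end $E$ is weakly ALE.}
The necks for different $\delta$ are product neighborhoods of the same end. So they have the same fundamental group, and the same constant $F_0$.

Let $r_i\to\infty$. Choose $\delta_i\to0$, with corresponding $h_i$ and $\rho_i$, so slowly that the following are negligible at the scale $r_i$: the number $e^a$ for the neck, the bound for $|\rho_i-d_{h_i}(p,\cdot)|$ on it, and the size of the part of $E$ outside it.

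Consider the necks with the metrics $r_i^{-2}h_i$ and the functions $\rho_i/r_i$. Where $\rho_i/r_i$ lies in a fixed compact subset of $(0,\infty)$, the curvature tends to zero. These regions do not collapse, because $F_0$ is fixed. By the Cheeger--Gromov theorem, a subsequence converges in $C^{1,1/2}$ to a flat manifold, with a function $\rho_\infty$ which maps it properly onto $(0,\infty)$ and has connected level sets. By (\ref{close}),
\begin{align*}
|\nabla\rho_\infty|=1,\qquad\nabla^2(\rho_\infty^2/2)=h_\infty .
\end{align*}
So the limit is $(\mathbf{R}^n\setminus\{0\})/\Gamma$, where $\Gamma$ acts freely on $S^{n-1}$ and $|\Gamma|=n\omega_n/F_0$.

The part of the neck where $\rho_i\le\lambda r_i$ has diameter $O(\lambda r_i)$ and volume $O(\lambda^nr_i^n)$. Together with (\ref{s2}) and (\ref{s3}), where now $\beta\to0$, this shows that $(\overline E,r_i^{-1}d_g,r_i^{-n}dV_g)$ converges to $\mathbf{R}^n/\Gamma$. The set of all such limits is connected, since the rescalings depend continuously on $r$. It is also finite, since $O(n)$ has only finitely many conjugacy classes of subgroups of a given order. So the limit is independent of the sequence.

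For large $i$, the hypersurface $\Sigma$ of Lemma \ref{neck} at the scale $r_i$ is diffeomorphic to $S^{n-1}/\Gamma$, by Cheeger--Gromov convergence. Patch the vector fields $\partial_t$ of that lemma together by a partition of unity along the neck. The result is smooth and transverse to $\Sigma$, and $\log\rho_i$ increases along it at rate $1+O(\Psi)$. Its flow identifies a neighborhood of the end with $\Sigma\times(0,\infty)$. Thus $E$ is weakly ALE.

\emph{Step 3: conclusion.}
Each weakly ALE end contributes $(\omega_n/|\Gamma_E|+o(1))r^n$ to $V_g(B_g(p,r))$. Together with (\ref{rest}), this proves (\ref{avr}).

Assume (\ref{thick}), and let $v>0$ be less than the lower limit there. Choose $J$ so that the left side of (\ref{rest}) is less than $(2/3)^nv$. If $x\in X_J$ is far from $p$, then $B_g(x,r(x)/2)$ misses the compact set $\partial X_J$. So it lies in $X_J\cap B_g(p,3r(x)/2)$ and has volume less than $v\,r(x)^n$. This contradicts (\ref{thick}), so $X_J$ is compact. Theorem \ref{ends} is proved.

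\section{Critical metrics}\label{crit}

We use two regularity results of Carron \cite[Sections 2.2 and 3.3]{Carron1} for complete solutions of (\ref{critical}). Their constants also depend on the coefficients of the system, but neither requires a lower volume bound.

(a) If every ball $B(y,s)\subset B(x,r)$ satisfies $\E(B(y,s))\le\epsilon s^{-n}V_g(B(y,s))$, and $\epsilon$ is small enough, then $|Rm|\le C\epsilon^{2/n}r^{-2}$ on $B(x,r/2)$.

(b) If $|Rm|\le\epsilon r^{-2}$ on $B(x,r)$ with $\epsilon<1$, then $|\nabla^kRm|\le C_k\epsilon r^{-2-k}$ on $B(x,r/2)$.

If $X$ is noncompact, a ball $B(y,s)\subset B(x,r)$ has $s\le2r$. So the hypothesis of (a) holds whenever $\sigma(x)>5r$, with $\sigma$ as in Section \ref{scale}.

\begin{proof}[Proof of Theorem \ref{bach}]
In view of Theorems \ref{volume} and \ref{ends}, it remains to show that a weakly ALE end $E$ is ALE of order $2$. For each small $\epsilon$, Step 1 above shows that $E$ is an infinite neck, and hence that $\sigma\ge r/2$ far out in $E$. By (a) and (b),
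\begin{align*}
|\nabla^kRm|=o(r^{-2-k})\quad\text{on }E,\text{ for all }k\ge0 .
\end{align*}
So the rescaled metrics converge smoothly to $\mathbf{R}^4/\Gamma$ away from the vertex. Patching the resulting charts on dyadic annuli, as at the end of \cite[Section 4]{TV1}, gives ALE coordinates of order $0$.

Ache and Viaclovsky \cite{AV} proved that a scalar-flat critical metric which is ALE of order $0$ is ALE of order $n-2$ in suitable coordinates. Their argument takes place on a single end. With $n=4$ it completes the proof.
\end{proof}

The same proof applies to scalar-flat critical metrics with $Rm\in L^{n/2}$ in any dimension $n\ge3$, and gives the order $n-2$. We also obtain an $\epsilon$-regularity theorem which involves the volume of only one ball. Compare \cite[Theorem 1.2]{TV2}, where a lower bound is needed for all small balls.

\begin{corollary}\label{eps}
There are $\epsilon_0$ and $C$, depending only on $n$ and the system (\ref{critical}), such that for a complete noncompact critical metric in dimension $n\ge3$,
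\begin{align*}
\int_{B(p,Cr)}|Rm|^{n/2}dV_g\le\epsilon_0\frac{Vol(B(p,r))}{r^n}\quad\text{implies}\quad\sup_{B(p,r)}|Rm|\le r^{-2}.
\end{align*}
\end{corollary}

\begin{proof}
Argue as in Section \ref{proofvol}, with $\epsilon$ small. If $C\ge C'$ and $\epsilon_0<1/C'$, then (\ref{second}) is impossible. So $\sigma(p)=400r$, and (a) applies on $B(p,2r)$.
\end{proof}

\section{Examples}\label{examples}

\emph{Ends which are not ALE.} The product of the unit $2$-sphere with a noncompact hyperbolic surface of finite area is locally conformally flat and scalar-flat, and has $Rm\in L^2$. So (\ref{thick}) cannot be omitted from the last assertion of Theorem \ref{bach}. Balls of any fixed radius far out in a cusp have arbitrarily small $\int|Rm|^2$, while $|Rm|$ is a nonzero constant. Thus the volume ratio cannot be omitted from Corollary \ref{eps}.

\emph{Infinitely many ALE ends.} Start with $dt^2+(1+t^2)g_{S^3}$ on $\mathbf{R}\times S^3$, which is invariant under the Hopf action. Remove tubes around two orbits, and change the metric invariantly near the boundary so that it has product collars $S^1\times S^2\times[0,1]$. Let $Y_j$ be the quotient by $\mathbf{Z}/2^j$. Join $Y_j$ to $Y_{j+1}$ by a collar of unit length along which the length of the circle is halved, and cap off the free boundary of $Y_0$. Each piece has $\int|Rm|^2=O(2^{-j})$. The result is complete, satisfies (A), and has two ALE ends with group $\mathbf{Z}/2^j$ for every $j$.

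\emph{The exponent.} Let $q>n/2$. For $a>1$ close to $1$, an end $dr^2+r^{2a}g_{S^{n-1}}$ has $Rm\in L^q$ and faster than Euclidean volume growth. Now let $q<n/2$. Attach copies of $\mathbf{R}^n$ to $\mathbf{R}^n$ by connected sums of size $2^{-j}$ at widely separated points. The result has $Rm\in L^q$ and infinite asymptotic volume ratio. With only $m$ copies, the asymptotic volume ratio is $m+1$ and $\int|Rm|^{n/2}\le Cm$. So the exponent $n/2$, and the linear dependence in Theorem \ref{volume}, are optimal.

\emph{The dimension.} Both cases of Theorem \ref{ends} fail for $n=2$. A smoothed cone of any angle satisfies (A). An end $dr^2+(r\log r)^2d\theta^2$ satisfies (B) and has faster than Euclidean area growth.

\end{document}
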